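\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Ha}{\mathbb{H}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\dist}{\mathbf{d}}
\newcommand{\BD}{\mathcal{BD}}
\newcommand{\QD}{\mathcal{QD}}
\newcommand{\Emb}{\mathcal{E}}
\newcommand{\Img}{\operatorname{Im}}
\newcommand{\Real}{\operatorname{Re}}
\newcommand{\id}{\operatorname{Id}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\begin{document}

\title[Carath\'eodory's metric and colliding zeros]{Carath\'eodory's Metric on Teichm\"uller Spaces and Colliding Zeros}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $S$ be a Riemann surface with $\dim\T(S)\ge2$. Lin and Markovi\'c \cite{L-M} proved that the Carath\'eodory and Teichm\"uller metrics on $\T(S)$ differ, with seven possible exceptions. We give a short proof of their theorem, which also shows that there are no exceptions. When the dimension is at least four, finite or infinite, the argument takes place in one coordinate disc, where a quadratic differential has a double zero close to a simple zero. The five remaining types of surface reduce to the 5-punctured sphere, for which we include a short version of Markovi\'c's proof.
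\end{abstract}

\maketitle

\section{Introduction}

The holomorphic maps from a complex Banach manifold to the upper half plane $\Ha$ define its Carath\'eodory pseudometric $\dist_C$. The maps in the opposite direction define its Kobayashi pseudometric. On the Teichm\"uller space $\T(S)$ of a Riemann surface $S$, the latter is the Teichm\"uller metric $\dist_\T$ (see \cite{Royden}, \cite{G-L}). We are concerned with the former.

Kra \cite{Kra} showed that $\dist_C=\dist_\T$ on the Teichm\"uller discs of quadratic differentials whose zeros have even order. Markovi\'c \cite{Markovic} showed that $\dist_C\ne\dist_\T$ for the 5-punctured sphere and for closed surfaces of genus at least two. Lin and Markovi\'c \cite[Theorem 1.1]{L-M} extended this to every $S$ with $\dim\T(S)\ge2$, leaving open the spaces
$$
\T^1_{0,0},\quad \T^1_{0,1},\quad \T^2_{0,0},\quad \T^1_{0,2},\quad \T^2_{0,1},\quad \T^3_{0,0},\quad \T^3_{0,1}.
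$$
Here $\T^b_{g,n}$ corresponds to genus $g$, with $n$ punctures and $b$ holes.

\begin{remark}
For analytically finite surfaces, the finer problem of finding all Teichm\"uller discs on which the two metrics agree is studied in \cite{G-M}, \cite{L-S}, \cite{A-A-N-Z}. These papers combine the method of \cite{Markovic} with Teichm\"uller dynamics.
\end{remark}

We give a simpler proof of the theorem of Lin and Markovi\'c. It applies without change to the seven spaces above.

\begin{theorem}\label{thm-main}
If $S$ is a Riemann surface and $2\le\dim\T(S)\le\infty$, then $\dist_C\ne\dist_\T$ on $\T(S)$.
\end{theorem}

\begin{remark}
There are conflicting statements in the literature about the universal Teichm\"uller space $\T^1_{0,0}$. Krushkal asserted in \cite{Krushkal-1} that the two metrics differ on this space, and in \cite{Krushkal-2}, \cite{Krushkal-3} that they agree. Theorem \ref{thm-main} contradicts the later assertion. We neither use nor analyse the arguments of these papers.
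\end{remark}

\subsection{A double zero next to a simple zero}
Let $\QD(X)$ be the Banach space of integrable holomorphic quadratic differentials on a Riemann surface $X$. For $0\ne\varphi\in\QD(X)$ put $\mu_\varphi=|\varphi|/\varphi$, and let $\tau^\varphi:\Ha\to\T(X)$ be the Teichm\"uller disc of $\varphi$. A \emph{retraction for $\varphi$} is a holomorphic map $\Phi:\T(X)\to\Ha$ with $\Phi\circ\tau^\varphi=\id$. If $\dist_C=\dist_\T$, then every $\varphi$ has a retraction (Lemma \ref{lemma-retract}). So we look for a differential which has none.

We impose two conditions. The first is automatic when $\dim\QD(X)<\infty$.

\begin{definition}
A non-zero $\varphi\in\QD(X)$ is tame if $\int_X\mu_\varphi\psi_n\to0$ for every bounded sequence $\psi_n\in\QD(X)$ which tends to zero locally uniformly.
\end{definition}

For the second condition, set
$$
W_t(z)=(z+3t)^3(z-2t)^2,\qquad D_t=\{z\in\C:|W_t(z)|<5\}.
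$$
Since $W_t'(z)=5z(z+3t)^2(z-2t)$, the critical values of $W_t$ are $0$ and $W_t(0)=108t^5$, and
\begin{equation}\label{eq-W}
z^2(z+3t)\,dz^2=d\zeta^2,\qquad\text{where}\quad \zeta=\tfrac25\sqrt{W_t(z)}.
\end{equation}

\begin{definition}
Let $t>0$. A $t$-chart for $\varphi\in\QD(X)$ is a conformal map $z$ from an open subset of $X$ onto $D_t$, in which $\varphi=z^2(z+3t)\,dz^2$.
\end{definition}

The main new result is the following local obstruction.

\begin{theorem}\label{thm-local}
There is an absolute constant $c_0>0$ with the following property. If $\varphi\in\QD(X)$ is tame, and has a $t$-chart with $t<c_0$ and $t\|\varphi\|_1<c_0$, then $\varphi$ has no retraction.
\end{theorem}

Such differentials exist as soon as four Taylor coefficients can be prescribed.

\begin{lemma}\label{lemma-exist}
Suppose $\dim\QD(X)\ge4$. Then there are tame differentials $\varphi_n\in\QD(X)$, with bounded norms, such that $\varphi_n$ has a $t_n$-chart and $t_n\to0$.
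\end{lemma}

\subsection{The 5-punctured sphere}
Dimensions two and three reduce to the following theorem from \cite{Markovic}. It is quoted in \cite{L-M}. We prove it here, so that Theorem \ref{thm-main} depends only on classical results.

\begin{theorem}[Markovi\'c]\label{thm-five}
There is a 5-punctured sphere $X$, and a non-zero $\varphi\in\QD(X)$, which has no retraction.
\end{theorem}

\subsection{Outline}
Suppose that $\varphi$ is as in Theorem \ref{thm-local} and has a retraction $\Phi$. Merge the two zeros in the $t$-chart into a triple zero, keeping the flat structure outside the chart. This gives a point $X^*\in\T(X)$ at distance $O(t^2)$ from $X$. Hence the first two derivatives of $\Phi$ at $X$ determine $\Phi(X^*)$ up to $O(t^6)$.

The first derivative is a multiple of $\varphi$. The Schwarz lemma shows that the second derivative is bounded on $L^2(|\varphi|)$. To leading order, the deformation from $X$ to $X^*$ can be concentrated at the double zero so that its $L^2(|\varphi|)$ norm is arbitrarily small. This determines the part of the second derivative that we need, and we obtain
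$$
\Img\Phi(X^*)=1-\frac{9\pi}{5\|\varphi\|_1}\,t^5+O(t^6).
$$
Now stretch the flat surface vertically by the factor two. The two zeros are joined by a horizontal segment, so $t$ does not change, while the area doubles. Comparing the two formulas, we find that $\Phi$ expands the distance between $X^*$ and its stretch. This is impossible.

This one argument replaces both parts of \cite{L-M}, namely the approximate embeddings of $\T^0_{0,5}$ obtained by pinching and the analysis of the 3-punctured disc. The topology of the surface plays no role in it.

\begin{remark}
The passage from $X$ to $X^*$ reverses the familiar operation of breaking up a zero (see \cite{E-M-Z}). The idea of looking for an obstruction in a weighted homogeneous local model was suggested by the example of Kohn and Nirenberg \cite{K-N}. The arguments that we adapt from \cite{Markovic}, \cite{G-M} and \cite{L-M} are credited where they appear.
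\end{remark}

\subsection{Organization}
Section \ref{sec-prelim} lists the classical facts we use. Section \ref{sec-main} deduces Theorem \ref{thm-main} from the three statements above. Theorem \ref{thm-local} is proved in Sections \ref{sec-deriv}--\ref{sec-local}, Lemma \ref{lemma-exist} in Section \ref{sec-exist}, and Theorem \ref{thm-five} in Section \ref{sec-five}.

\section{The Carath\'eodory metric and Teichm\"uller discs}\label{sec-prelim}

\subsection{Teichm\"uller spaces}
Let $X$ be a hyperbolic Riemann surface. Write $\BD(X)$ for the Banach space of bounded Beltrami differentials on $X$, and $\BD_1(X)$ for its open unit ball. The class of $\mu\in\BD_1(X)$ in $\T(X)$ is denoted by $[\mu]$ (homotopies are relative to the ideal boundary). We normalise $\dist_\T$ as the logarithm of the extremal dilatation, and we give $\Ha$ the metric $d_\Ha$ of curvature $-1$. Set
$$
M(\lambda)=\frac{i-\lambda}{i+\lambda},\qquad \tau^\varphi(\lambda)=[M(\lambda)\mu_\varphi],\qquad\lambda\in\Ha .
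$$
If $\varphi=d\zeta^2$ locally, and $\zeta=\xi+i\eta$, then $\xi+\lambda\eta$ is a holomorphic coordinate on $\tau^\varphi(\lambda)$. We use the following standard facts (see \cite{G-L}).
\begin{enumerate}
\item[(T1)] The projection $\BD_1(X)\to\T(X)$ is holomorphic. The kernel of its derivative at $0$ is the annihilator of $\QD(X)$ under the pairing $\int_X\mu\psi$. A change of base point is a biholomorphic isometry.
\item[(T2)] Each $\tau^\varphi$ is an isometric embedding.
\item[(T3)] The spaces $\T(X)$ and $\QD(X)$ have dimension $3g-3+n$ if $X$ is a closed surface of genus $g$ with $n$ punctures. Otherwise both are infinite dimensional.
\end{enumerate}

\begin{claim}\label{claim-disc}
Let $D\subset X$ be a closed disc with smooth boundary, and let $f_1,f_2:D\to\C$ be quasiconformal embeddings which agree on $\partial D$. Then their Beltrami dilatations, extended by zero, define the same point of $\T(X)$.
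\end{claim}
\begin{proof}
Extend $f_2^{-1}\circ f_1$ by the identity. The resulting quasiconformal map of $X$ is conformal between the two complex structures, and it is homotopic to the identity by a homotopy supported in $D$.
\end{proof}

\subsection{Holomorphic retractions}
By definition, $\dist_C(Y_1,Y_2)$ is the supremum of $d_\Ha(\Phi(Y_1),\Phi(Y_2))$ over holomorphic maps $\Phi:\T(X)\to\Ha$. The Schwarz lemma gives $\dist_C\le\dist_\T$. In particular, every such $\Phi$ satisfies
\begin{equation}\label{eq-harnack}
\Img\Phi(Y_2)\le e^{\dist_\T(Y_1,Y_2)}\,\Img\Phi(Y_1).
\end{equation}
The next lemma is well known (see \cite[Lemma 1.3]{G-M} and \cite[Section 2]{L-M}).

\begin{lemma}\label{lemma-retract}
If $\dist_C=\dist_\T$ on $\T(X)$, then every non-zero $\varphi\in\QD(X)$ has a retraction.
\end{lemma}
\begin{proof}
By (T2) there are holomorphic maps $\Phi_n:\T(X)\to\Ha$ with $\Phi_n(\tau^\varphi(i))=i$ and $\Phi_n(\tau^\varphi(2i))\to2i$. By Tychonoff's theorem, a subnet of the functions $M\circ\Phi_n$ converges pointwise. The limit is bounded, and by Montel's theorem it is holomorphic on every holomorphic disc. So it is holomorphic. By the maximum principle it takes values in the unit disc $\D$, and we can write it as $M\circ\Phi$. The self-map $\Phi\circ\tau^\varphi$ of $\Ha$ fixes two points, so it is the identity.
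\end{proof}

\section{Proof of Theorem \ref{thm-main}}\label{sec-main}

By Lemma \ref{lemma-retract}, it is enough to find one non-zero differential, on one surface in $\T(S)$, which has no retraction. If $\dim\T(S)\ge4$, this is provided by Lemma \ref{lemma-exist} and Theorem \ref{thm-local}.

Otherwise $S$ has genus $g$ and $n$ punctures, where $(g,n)$ is one of
$$
(0,5),\quad(0,6),\quad(2,0),\quad(1,2),\quad(1,3).
$$
Let $X=\widehat\C\setminus P$ and $\varphi$ be as in Theorem \ref{thm-five}, which settles the first case. Consider a finite cover $\pi$ of $\widehat\C$, branched only over $P$. Form $Y$ from the covering surface by removing a subset of $\pi^{-1}(P)$ which contains all the unramified points of $\pi^{-1}(P)$. A simple pole becomes a regular point or a zero at a ramification point, so $\pi^*\varphi\in\QD(Y)$. Pulling back complex structures gives a holomorphic map $\pi^*:\T(X)\to\T(Y)$ with $\pi^*\circ\tau^\varphi=\tau^{\pi^*\varphi}$. If $\Phi$ were a retraction for $\pi^*\varphi$, then $\Phi\circ\pi^*$ would be one for $\varphi$. So $\pi^*\varphi$ has no retraction.

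The double cover branched over two points of $P$ gives the type $(0,6)$. A further double cover, branched over these six punctures, gives $(2,0)$. The double cover branched over four points of $P$ gives $(1,2)$, and removing one ramification point gives $(1,3)$. \qed

\section{The first two derivatives of a retraction}\label{sec-deriv}

Let $\Phi$ be a retraction for $\varphi\in\QD(X)$. Define $F:\BD_1(X)\to\D$ by $F(\mu)=M(\Phi([\mu]))$. Then $F(c\mu_\varphi)=c$ for $c\in\D$. By the Cauchy estimates,
\begin{equation}\label{eq-taylor}
F(\mu)=L(\mu)+Q(\mu,\mu)+O(\|\mu\|_\infty^3),\qquad\|\mu\|_\infty\le\tfrac12,
\end{equation}
where $L$ is linear of norm at most one, $Q$ is symmetric and bilinear, and the implied constant is absolute. We say that $\Phi$ is \emph{regular} if
\begin{equation}\label{eq-L}
L(\nu)=\frac1{\|\varphi\|_1}\int_X\nu\varphi\qquad\text{for all }\nu\in\BD(X).
\end{equation}

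\subsection{The first derivative}
The following argument is the one used for Jenkins--Strebel differentials in the appendix of \cite{L-M}.

\begin{lemma}\label{lemma-first}
If $\varphi$ is tame, then every retraction for $\varphi$ is regular.
\end{lemma}
\begin{proof}
By (T1), $L$ lies in the unit ball of $\QD(X)^{**}$. Fix $\nu\in\BD(X)$. The unit ball of a Banach space is weak-$*$ dense in that of its bidual, so there are $\psi_n\in\QD(X)$ with
$$
\|\psi_n\|_1\le1,\qquad\int_X\nu\psi_n\to L(\nu),\qquad\int_X\mu_\varphi\psi_n\to L(\mu_\varphi)=1.
$$
We may assume that $\psi_n\to\psi$ locally uniformly, where $\|\psi\|_1\le1$. Tameness gives $\int_X\mu_\varphi\psi=1$. Thus $\psi/\varphi\ge0$, and $\psi=\varphi/\|\varphi\|_1$. As $\|\psi\|_1=1$, no mass is lost in the limit, and $\|\psi_n-\psi\|_1\to0$. Hence $L(\nu)=\int_X\nu\psi$.
\end{proof}

\subsection{The second derivative}
For $f\in L^\infty(X)$ and $\nu\in\BD(X)$, put
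$$
m(f)=\frac1{\|\varphi\|_1}\int_Xf|\varphi|,\qquad\|\nu\|_\varphi=m(|\nu|^2)^{1/2}.
$$

\begin{lemma}\label{lemma-second}
Suppose that $\Phi$ is regular. Then
\begin{enumerate}
\item the derivative of $F$ at $c\mu_\varphi$ equals $L$, for every $c\in\D$,
\item $|Q(\nu_1,\nu_2)|\le2\|\nu_1\|_\varphi\|\nu_2\|_\varphi$, for all $\nu_1,\nu_2\in\BD(X)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $f\in L^\infty(X)$ be real valued, and let $s\in\R$. The function $h(c)=F(ce^{isf}\mu_\varphi)/c$ is holomorphic on $\D$, with $|h|\le1$ and $h(0)=m(e^{isf})$. We have
$$
1-|h(0)|^2\le2\big(1-m(\cos sf)\big)\le s^2m(f^2).
$$
The Schwarz--Pick inequality $|h(c)-h(0)|\le\frac{|c|}{1-|c|}(1-|h(0)|^2)$ now gives
\begin{equation}\label{eq-pick}
\big|F(ce^{isf}\mu_\varphi)-L(ce^{isf}\mu_\varphi)\big|\le\frac{|c|^2}{1-|c|}\,s^2m(f^2).
\end{equation}
Differentiating at $s=0$ proves (1), because the differentials $f\mu_\varphi$ span $\BD(X)$ over $\C$.

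It follows from (1) that $Q(\mu_\varphi,\cdot)=0$. Dividing (\ref{eq-pick}) by $|c|^2$ and letting $c\to0$, we therefore get
$$
\big|Q\big((e^{isf}-1)\mu_\varphi,(e^{isf}-1)\mu_\varphi\big)\big|\le s^2m(f^2).
$$
Divide by $s^2$ and let $s\to0$. This gives $|Q(f\mu_\varphi,f\mu_\varphi)|\le m(f^2)$. By polarization, $|Q(f_1\mu_\varphi,f_2\mu_\varphi)|\le m(f_1^2)^{1/2}m(f_2^2)^{1/2}$ for real $f_1,f_2$. Splitting complex functions into real and imaginary parts proves (2).
\end{proof}

\subsection{Stretching}
Let $X_2=\tau^\varphi(2i)$. This is the surface $X$ with the coordinates $\xi+2i\eta$, marked by the identity. It carries the differential $\varphi_2=(d\xi+2i\,d\eta)^2$. Note that $|\varphi_2|=2|\varphi|$ as measures.

\begin{lemma}\label{lemma-move}
If $\Phi$ is a regular retraction for $\varphi$, then $\Phi/2$ is a regular retraction for $\varphi_2$.
\end{lemma}
\begin{proof}
Let $N(c)=M(2M^{-1}(c))$, an automorphism of $\D$. For $\sigma$ in the unit ball of $L^\infty(X)$, the differentials $\sigma\mu_{\varphi_2}$ on $X_2$ and $(N\circ\sigma)\mu_\varphi$ on $X$ define the same complex structure. So the function $F_2$ associated with $\Phi/2$ satisfies
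$$
F_2(\sigma\mu_{\varphi_2})=N^{-1}\big(F((N\circ\sigma)\mu_\varphi)\big).
$$
The right hand side equals $\sigma$ when $\sigma$ is constant. By Lemma \ref{lemma-second}(1), its derivative at $\sigma=0$ is $m$. Since $m$ is also the mean with respect to $|\varphi_2|$, the lemma follows.
\end{proof}

\section{The surface $X^*$}\label{sec-star}

In this section and the next, $\varphi\in\QD(X)$ has a $t$-chart $z:U\to D_t$. We assume that $t$ is smaller than a suitable absolute constant. Then $D_t$ is a smooth Jordan domain containing $\overline\D$, and $|W_t|<1$ on the disc $|z|\le3/4$. All implied constants are absolute.

\subsection{Merging the zeros}
For $|z|>3t$, consider the following fifth root of $W_t$:
$$
f_t(z)=z\Big(1+\frac{3t}z\Big)^{3/5}\Big(1-\frac{2t}z\Big)^{2/5}=z+t+\sum_{n\ge1}b_nz^{-n}.
$$
With $u=t/z$, we have $(f_t(z)/z)^5=1+5u-5u^2-45u^3+108u^5$. Comparing coefficients gives
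\begin{equation}\label{eq-b}
b_1=-3t^2,\qquad b_2=t^3,\qquad b_3=-5t^4,\qquad b_4=\tfrac{27}5t^5.
\end{equation}
By (\ref{eq-W}), we have $\varphi=w^3dw^2$ in the coordinate $w=f_t(z)$. We form $X^*$ by continuing this coordinate across the middle of the chart.

\begin{definition}
A filling is a quasiconformal homeomorphism of $\C$ which agrees with $f_t$ outside a compact subset of $D_t$. We set $X^*=[\mu]\in\T(X)$, where $\mu$ is the Beltrami dilatation of a filling, read in the $t$-chart and extended by zero.
\end{definition}

By Claim \ref{claim-disc}, the point $X^*$ does not depend on the filling. To construct one, fix a smooth function $\chi_0$ which is $0$ for $|z|\le1/2$ and $1$ for $|z|\ge3/4$. Put
\begin{equation}\label{eq-g}
g_t=\chi_0\cdot(f_t-z-t).
\end{equation}
The first derivatives of $g_t$ are $O(t^2)$ on $\C$, so $z+t+g_t$ is a filling.

\subsection{Merging commutes with stretching}

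\begin{lemma}\label{lemma-commute}
The differential $\varphi_2\in\QD(X_2)$ has a $t$-chart, with the same $t$, for which
$$
\dist_\T(X^*,X_2^*)\le\log2.
$$
\end{lemma}
\begin{proof}
For $1\le K\le2$, define a $K$-quasiconformal homeomorphism $a_K$ of $\C$ by
$$
a_K\big((\xi+i\eta)^2\big)=(\xi+iK\eta)^2,\qquad\xi,\eta\in\R.
$$
Then $|W|\le|a_K(W)|\le4|W|$. The isotopy $a_K$ fixes $[0,\infty)$ pointwise, so it fixes the critical values of both $W_t$ and $w\mapsto w^5$. It therefore lifts to isotopies $A_K$ and $A_K^*$ of $\C$, starting at the identity, such that
$$
W_t(A_K(z))=a_K(W_t(z)),\qquad A_K^*(w)^5=a_K(w^5).
$$
These lifts are $K$-quasiconformal. If $|W_t(z)|\ge1$, then
\begin{equation}\label{eq-commute}
f_t(A_K(z))=A_K^*(f_t(z)).
\end{equation}
Indeed, both sides are continuous fifth roots of the non-vanishing function $K\mapsto a_K(W_t(z))$, and they agree for $K=1$.

Put $z_2=A_2\circ z$. Where $\frac25\sqrt{W_t(z)}=\xi+i\eta$, we have $\frac25\sqrt{W_t(z_2)}=\xi+2i\eta$. So $z_2$ is a holomorphic coordinate on $X_2$, and $\varphi_2=z_2^2(z_2+3t)\,dz_2^2$ by (\ref{eq-W}). The image of $z_2$ contains $D_t$, so $z_2$ restricts to a $t$-chart.

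Let $f=z+t+g_t$. By (\ref{eq-commute}), the map $\tilde f=A_2^*\circ f\circ A_2^{-1}$ agrees with $f_t$ where $|W_t|\ge4$, so it is a filling. Use $f$ to construct $X^*$, and $\tilde f$ to construct $X_2^*$. On $U$, these two surfaces have the holomorphic coordinates $f\circ z$ and $\tilde f\circ z_2=A_2^*\circ f\circ z$. Outside a compact subset of $U$, they agree with $X$ and $X_2$. Hence the identity map $X^*\to X_2^*$ is $2$-quasiconformal.
\end{proof}

\section{Proof of Theorem \ref{thm-local}}\label{sec-local}

Suppose that $\Phi$ is a regular retraction for $\varphi$. We compute $\Phi(X^*)$.

\subsection{The second derivative at a double zero}
We regard bounded functions on $\overline\D\subset D_t$ as Beltrami differentials on $X$, using the chart and extending by zero. For a smooth function $g$ on $\overline\D$, put $\|g\|=\sup(|g_z|+|g_{\bar z}|)$. If $\|g\|\le1/2$, then $z+g$ is a quasiconformal embedding of $\overline\D$, with dilatation $\mu_g=g_{\bar z}/(1+g_z)$. By (\ref{eq-taylor}),
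\begin{equation}\label{eq-Fg}
F(\mu_g)=L(g_{\bar z})+B(g,g)+O(\|g\|^3),
\end{equation}
where $B$ is the symmetric bilinear form
$$
B(g,h)=Q(g_{\bar z},h_{\bar z})-\tfrac12L(g_{\bar z}h_z+g_zh_{\bar z})=O(\|g\|\,\|h\|).
$$
By Claim \ref{claim-disc}, the value $F(\mu_g)$ depends only on the restriction of $g$ to $\partial\D$. Replacing $g$ by $sg$ in (\ref{eq-Fg}) and taking the coefficient of $s^2$, we see that the same is true of $B(g,g)$. By polarization, $B(g,h)$ depends only on the boundary values of $g$ and $h$.

\begin{lemma}\label{lemma-B}
If $h=1/z$ on $\partial\D$, then for every $g$ we have
$$
B(g,h)=\frac1{4i\|\varphi\|_1}\int_{\partial\D}(z+3t)\,g\,dz.
$$
\end{lemma}
\begin{proof}
We may assume that $g=0$ for $|z|\le1/2$. We may also assume that $h=\chi/z$, where $\chi$ is any smooth function which is $0$ near the origin and $1$ for $|z|\ge1/2$. Then $g_zh_{\bar z}=0$ and $g_{\bar z}h_z=-g_{\bar z}/z^2$. By (\ref{eq-L}),
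$$
B(g,h)=Q(g_{\bar z},h_{\bar z})+\frac1{2\|\varphi\|_1}\int_\D(z+3t)\,g_{\bar z}\,dxdy.
$$
By Stokes' theorem, the last term is the expression in the lemma. Since $\varphi$ has a double zero at the origin,
$$
\|h_{\bar z}\|_\varphi^2=\frac1{\|\varphi\|_1}\int_\D|z+3t|\,|\chi_{\bar z}|^2\,dxdy.
$$
This can be made arbitrarily small. For instance, take for $\chi$ a smoothing of the function $1+\delta\log(4|z|)$ truncated to lie in $[0,1]$, whose Dirichlet integral is $2\pi\delta$. By Lemma \ref{lemma-second}(2), the term $Q(g_{\bar z},h_{\bar z})$ then tends to zero with $\delta$. As $B(g,h)$ does not depend on $\chi$, the lemma follows.
\end{proof}

\subsection{The value of $\Phi$ at $X^*$}

\begin{lemma}\label{lemma-value}
We have
$$
\Img\Phi(X^*)=1-\frac{9\pi}{5\|\varphi\|_1}\,t^5+O(t^6).
$$
\end{lemma}
\begin{proof}
Let $g=g_t$ be given by (\ref{eq-g}), and let $h=\chi_0/z$. Then $X^*=[\mu_g]$, and
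$$
\|g\|=O(t^2),\qquad\|g-b_1h\|=O(t^3).
$$
On $\partial\D$ we have $g=\sum b_nz^{-n}$. So (\ref{eq-L}) and Stokes' theorem give
$$
L(g_{\bar z})=\frac1{2i\|\varphi\|_1}\int_{\partial\D}z^2(z+3t)\,g\,dz=\frac\pi{\|\varphi\|_1}(b_4+3tb_3).
$$
Lemma \ref{lemma-B} gives
$$
B(g,h)=\frac\pi{2\|\varphi\|_1}(b_2+3tb_1),\qquad B(h,h)=\frac{3\pi t}{2\|\varphi\|_1}.
$$
Since $B(g-b_1h,g-b_1h)=O(t^6)$, we obtain
$$
B(g,g)=2b_1B(g,h)-b_1^2B(h,h)+O(t^6)=\frac\pi{\|\varphi\|_1}\Big(b_1b_2+\frac32tb_1^2\Big)+O(t^6).
$$
By (\ref{eq-b}),
\begin{equation}\label{eq-sum}
b_4+3tb_3+b_1b_2+\frac32tb_1^2=\Big(\frac{27}5-15-3+\frac{27}2\Big)t^5=\frac9{10}t^5.
\end{equation}
Thus (\ref{eq-Fg}) becomes
$$
F(\mu_g)=\frac{9\pi}{10\|\varphi\|_1}\,t^5+O(t^6).
$$
This is $O(t^5)$, because $\|\varphi\|_1\ge\int_\D|\varphi|$ is bounded below by an absolute constant. The lemma now follows from $M^{-1}(c)=i-2ic+O(|c|^2)$.
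\end{proof}

\begin{remark}
The combinations $b_4+b_1b_2$ and $b_3+\frac12b_1^2$ in (\ref{eq-sum}) are two of the Grunsky coefficients of $f_t$.
\end{remark}

\subsection{End of the proof}
Suppose that $\varphi$ is tame and has a retraction $\Phi$. By Lemma \ref{lemma-first}, $\Phi$ is regular, so Lemma \ref{lemma-value} applies to it. By Lemmas \ref{lemma-move} and \ref{lemma-commute}, that lemma also applies to the retraction $\Phi/2$ for $\varphi_2$. Since $\|\varphi_2\|_1=2\|\varphi\|_1$, we get
$$
\frac12\Img\Phi(X_2^*)-\Img\Phi(X^*)=\frac{9\pi}{10\|\varphi\|_1}\,t^5+O(t^6).
$$
The left hand side is at most zero, by (\ref{eq-harnack}) and Lemma \ref{lemma-commute}. The right hand side is positive when $t\|\varphi\|_1$ is smaller than an absolute constant. This proves Theorem \ref{thm-local}. \qed

\section{Proof of Lemma \ref{lemma-exist}}\label{sec-exist}

\subsection{Differentials of least norm}
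Take four linearly independent elements of $\QD(X)$. Their Wronskian in a local coordinate $u$ is non-zero at some point $p$, and we may assume $u(p)=0$. So the map $j:\QD(X)\to\C^4$, which records the first four Taylor coefficients at $p$, is onto. Let $\varphi_n$ have the least norm among the elements of $\QD(X)$ of the form
$$
\Big(\frac1n u^2+u^3+O(u^4)\Big)du^2.
$$
It exists by Montel's theorem and Fatou's lemma. The norms $\|\varphi_n\|_1$ are bounded, since $j$ has a linear right inverse.

\begin{claim}
Each $\varphi_n$ is tame.
\end{claim}
\begin{proof}
Let $\psi\in\ker j$. The function $s\mapsto\|\varphi_n+s\psi\|_1$, $s\in\R$, has a minimum at $0$. By dominated convergence, its derivative there is $\Real\int_X\mu_{\varphi_n}\psi$. Applying this to $\psi$ and $i\psi$, we see that the functional $\psi\mapsto\int_X\mu_{\varphi_n}\psi$ vanishes on $\ker j$. So it is a linear combination of four Taylor coefficients, and these are continuous under locally uniform convergence.
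\end{proof}

Non-zero constant multiples of tame differentials are tame, so we are free to rescale the $\varphi_n$.

\subsection{The charts}
After passing to a subsequence, $\varphi_n$ converges locally uniformly to a differential with a zero of order exactly three at $p$. After multiplying the whole sequence by a large constant, we find a coordinate $v$, centred at $p$ and defined for $|v|<4$, in which the limit is $v^3dv^2$. By Hurwitz's theorem, for large $n$ we have
$$
\varphi_n=v^2(v-v_n)\,e_n(v)\,dv^2,\qquad|v|<3,
$$
where $0\ne v_n\to0$, and the holomorphic functions $e_n$ tend to $1$ uniformly. The primitive of $\sqrt{\varphi_n}$ vanishing at $v_n$ is $(v-v_n)^{3/2}$ times a holomorphic function. So
$$
V_n(v)=\Big(\frac52\int_{v_n}^v\sqrt{\varphi_n}\Big)^2
$$
is holomorphic for $|v|<3$, and $V_n\to v^5$. For large $n$, it has a fifth root $w_n$ on $1<|v|<3$, with $w_n\to v$. Then $w_n$ is univalent near the circle $|v|=2$, and $\varphi_n=w_n^3dw_n^2$ there.

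Use $w_n$ to glue the disc $|v|\le2$ to the exterior of the curve $w_n(\{|v|=2\})$ in the $w$-sphere. The result is a Riemann sphere. On it, $\varphi_n$ and $w^3dw^2$ combine to a quadratic differential with one double zero, one simple zero, and a single pole. In a suitable global coordinate $z$, this differential is
$$
z^2(z+3t_n)\,dz^2,\qquad t_n\in\C\setminus\{0\}.
$$
By (\ref{eq-W}), the function $W_{t_n}(z)$ equals $V_n$ on the disc, and so it equals $w^5$ on the exterior. In particular, $108t_n^5=V_n(0)\to0$. For large $n$ we have $|w|^5>5$ on the exterior and its boundary. So $D_{t_n}$ lies in the disc $|v|<2$, which is part of $X$.

Finally, replace $z$, $t_n$, $\varphi_n$ by $cz$, $ct_n$, $c^5\varphi_n$, where $c=|t_n|/t_n$. Then $t_n>0$, and $z$ is a $t_n$-chart for $\varphi_n$. \qed

\section{$L$-shaped 5-punctured spheres}\label{sec-five}

It remains to prove Theorem \ref{thm-five}. The example and the plan of the proof are Markovi\'c's \cite{Markovic}. One makes the retraction linear on a polyplane, and then finds a logarithmic singularity at the boundary of the polyplane. For the first step we take a limit under translations, as in \cite{Gekhtman} and \cite{G-M} (see also \cite{Edigarian}). For the second step we look at the derivative of the retraction instead of its values, so that a rough estimate is enough.

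\subsection{The polyplane}
Place a rectangle of width $w_1$ on top of a rectangle of width $w_2>w_1$, with their left sides aligned. The double of this $L$-shaped hexagon, punctured at the five convex corners, is a 5-punctured sphere. It carries the differential induced by $d\zeta^2$. We call it a \emph{pillowcase of ratio} $w_1/w_2$. The two rectangles double to horizontal cylinders $\Pi_1$ and $\Pi_2$.

Fix $0<q<1$, and let $(X,\varphi)$ be the pillowcase made from two squares, of sides $w_1=q$ and $w_2=1$. Let $\alpha_j$ be the proportion of the area of $X$ which lies in $\Pi_j$. Define a holomorphic map $\Emb:\Ha^2\to\T(X)$ by
$$
\Emb(\lambda_1,\lambda_2)=[\mu],\qquad\text{where}\quad\mu=M(\lambda_j)\mu_\varphi\ \text{ on }\Pi_j.
$$
Write $\Pi_j=(\R/2w_j\Z)\times(0,w_j)$. The shear $(\xi,\eta)\mapsto(\xi+2\eta,\eta)$ is the identity on the boundary of each cylinder, so it defines a homeomorphism of $X$. Pulling back complex structures by it gives a biholomorphism $T$ of $\T(X)$ such that
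$$
T(\Emb(\lambda_1,\lambda_2))=\Emb(\lambda_1+2,\lambda_2+2).
$$

\begin{lemma}\label{lemma-linear}
If $\varphi$ has a retraction, then there is a holomorphic map $\Psi:\T(X)\to\Ha$ with $\Psi(\Emb(\lambda_1,\lambda_2))=\alpha_1\lambda_1+\alpha_2\lambda_2$.
\end{lemma}
\begin{proof}
Let $\Phi$ be a retraction, and put $f=\Phi\circ\Emb$. Then $f(\lambda,\lambda)=\lambda$. By Lemmas \ref{lemma-first} and \ref{lemma-second}(1), we have $\partial f/\partial\lambda_1=\alpha_1$ on the diagonal.

Fix $s\in\R$, and put $G(\lambda)=f(\lambda+s,\lambda)$. For $y>0$, the function $\omega\mapsto f(iy+y\omega,iy)/y$ maps $\D$ to $\Ha$ and $0$ to $i$. So its Taylor coefficients are bounded by $2$. Taking $\omega=s/y$, we get
\begin{equation}\label{eq-G}
G(iy)=iy+\alpha_1s+O(1/y),\qquad y\to\infty.
\end{equation}
By Nevanlinna's theorem \cite[Chapter II]{Donoghue}, the holomorphic self-map $G$ of $\Ha$ has the form
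$$
G(\lambda)=a\lambda+b+\int_\R\Big(\frac1{x-\lambda}-\frac x{1+x^2}\Big)d\kappa(x),
$$
where $a=\lim_{y\to\infty}G(iy)/(iy)$, $b\in\R$, and $\kappa$ is a positive measure. By (\ref{eq-G}), we have $a=1$, and $\int y^2(x^2+y^2)^{-1}d\kappa=y(\Img G(iy)-y)$ stays bounded as $y\to\infty$. So $\kappa$ is finite. Using (\ref{eq-G}) again, we find that
$$
G(\lambda)=\lambda+\alpha_1s+\int_\R\frac{d\kappa(x)}{x-\lambda}.
$$
By dominated convergence, $G(\lambda+2n)-2n\to\lambda+\alpha_1s$ as $n\to\infty$.

The maps $\Phi\circ T^n-2n$ take values in $\Ha$ and send $X$ to $i$. Let $\Psi$ be a subsequential limit. We have shown that $\Psi(\Emb(\lambda+s,\lambda))=\lambda+\alpha_1s$ for all $s\in\R$ and $\lambda\in\Ha$. The identity theorem completes the proof.
\end{proof}

Up to scale, every pillowcase $(Y,\psi)$ of ratio $q$ has the form $Y=\Emb(iy_1,iy_2)$ with $y_1,y_2>0$. Its Teichm\"uller disc is $\tau^\psi(\lambda)=\Emb(y_1\lambda,y_2\lambda)$. So $\Psi/(\alpha_1y_1+\alpha_2y_2)$ is a retraction for $\psi$, and Lemma \ref{lemma-first} gives the following.

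\begin{claim}\label{claim-dPsi}
At every pillowcase $(Y,\psi)$ of ratio $q$, the cotangent vector $d\Psi\in\QD(Y)$ is a non-zero multiple of $\psi$.
\end{claim}

\subsection{A path of pillowcases}
For small $x,r\ge0$, let
$$
Y_x=\C\setminus\{-1,x,1,2\},\qquad\psi_{x,r}=\frac{z-x+r}{(z+1)(z-x)(z-1)(z-2)}\,dz^2.
$$
If $r>0$, the Schwarz--Christoffel map $\int\sqrt{\psi_{x,r}}$ takes $\Ha$ onto an $L$-shaped hexagon, and takes $x-r$ to the reflex corner. So $(Y_x,\psi_{x,r})$ is a pillowcase. Its widths are
$$
w_1(x,r)=\int_x^1\sqrt{1+\frac r{y-x}}\,\rho(y)\,dy,\qquad
w_2(x,r)=\int_2^\infty\sqrt{1+\frac r{y-x}}\,\rho(y)\,dy,
$$
where $\rho(y)=|(y+1)(y-1)(y-2)|^{-1/2}$. Put $q(x,r)=w_1(x,r)/w_2(x,r)$, also for $r=0$. Below, $\asymp$ means that the ratio of the two sides lies between two positive constants.

\begin{claim}\label{claim-r}
For each small $x>0$ there is $r(x)>0$ with $q(x,r(x))=q(0,0)$. As $x\to0$, we have $r(x)\to0$ and $r(x)\log(1/r(x))\asymp x$.
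\end{claim}
\begin{proof}
The integral $w_2(x,0)$ does not depend on $x$, so $q(0,0)-q(x,0)\asymp x$. Next, $\sqrt{1+s}-1\asymp\min(s,\sqrt s)$ for $s>0$. Hence $w_2(x,r)-w_2(x,0)=O(r)$. In $w_1(x,r)-w_1(x,0)$, the interval $[x+r,1/2]$ contributes an amount $\asymp r\log(1/r)$, and the rest contributes $O(r)$. Thus
$$
q(x,r)-q(x,0)\asymp r\log(1/r),
$$
uniformly for small $x$ and $r$. The claim follows from the intermediate value theorem.
\end{proof}

\subsection{Proof of Theorem \ref{thm-five}}
Take $q=q(0,0)$. By Claim \ref{claim-r} this is the ratio of a pillowcase, so $0<q<1$. Suppose that the corresponding $\varphi$ has a retraction, and let $\Psi$ be as in Lemma \ref{lemma-linear}.

Mark $Y_x$ by doubling a homeomorphism from the hexagon of $X$ to the closed half plane which matches the corresponding punctures. Any two such homeomorphisms are isotopic relative to the punctures. So for $x>0$ this is the marking which $\Emb$ gives to the pillowcase $(Y_x,\psi_{x,r(x)})$. The path $x\mapsto Y_x\in\T(X)$ extends holomorphically to complex $x$ near $0$. At $Y_x$ we can write
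$$
d\Psi=\frac{\beta_1(x)(z-x)+\beta_0(x)}{(z+1)(z-x)(z-1)(z-2)}\,dz^2.
$$
Up to a constant factor, the residues at $x$ and $2$ are the partial derivatives of $\Psi$ with respect to the positions of these two punctures. So $\beta_0$ and $\beta_1$ are holomorphic near $x=0$.

By Claim \ref{claim-dPsi}, for small $x>0$ we have $\beta_1(x)\ne0$ and $r(x)=\beta_0(x)/\beta_1(x)$. Since $0<r(x)\to0$, it follows that $r(x)\asymp x^k$ for some integer $k\ge1$. Claim \ref{claim-r} then gives $x^k\log(1/x)\asymp x$, which is false for every $k$. So $\varphi$ has no retraction. \qed

\end{document}
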